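\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rH}{\mathrm{H}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fP}{\mathfrak{P}}
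\newcommand{\sn}{\mathsf{n}}
\newcommand{\sm}{\mathsf{m}}
\newcommand{\bt}{\boldsymbol{\theta}}
\newcommand{\ks}{\boldsymbol{\kappa}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\cork}{cork}
\DeclareMathOperator{\spc}{sp}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\pf}{pf}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}
\title[$\sha$ and Heegner points at every prime]{On the finiteness of Tate--Shafarevich groups via Heegner points at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that derived Heegner points detect whether $\sha(E/\Q)[p^\infty]$ is finite for \emph{every} elliptic curve $E$ over $\Q$ and \emph{every} prime $p$, with no condition on the reduction at $p$ or on the Galois image. Taking all primes together, we obtain a criterion for the finiteness of the whole group $\sha(E/\Q)$. This extends a theorem of C.-H.~Kim. Kolyvagin's conjecture is not assumed. We prove that its conclusion always holds once the trace in the definition of the derived points is replaced by a suitable test vector of $p$-power conductor, and that the resulting points are unique up to a scalar. No main conjecture is used.
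\end{abstract}
\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over $\Q$ of conductor $N$, let $p$ be a prime, and let $K$ be an imaginary quadratic field in which the primes dividing $N$ split. These are our only standing assumptions. We prove the following.
\begin{itemize}
\item (Thms.~\ref{thm:finite} and \ref{thm:whole}) The finiteness of $\sha(E/\Q)[p^\infty]$, and also that of $\sha(E/\Q)$, is equivalent to a rationality property of derived Heegner points.
\item (Thm.~\ref{thm:exist}) Kolyvagin's non-vanishing statement holds for a suitable test vector at $p$.
\item (Thm.~\ref{thm:structure}) The resulting points determine the Selmer corank and generate the divisible part of the Selmer group.
\end{itemize}

\subsection{The finiteness criterion}
\subsubsection{}
Write $E^+=E$, let $E^-$ be its quadratic twist by $K$, and put $r^\pm=\cork_{\Z_p}\Sel(\Q,E^\pm[p^\infty])$. When $r^+\geq 2$, Kim \cite[Thm.~1.1]{Kim} proved that $\sha(E/\Q)[p^\infty]$ is finite exactly when certain derived Heegner points, whose conductors have $r^+-1$ prime factors, are congruent to rational points. He assumes that $E$ has no complex multiplication, that $p\geq5$ is a prime of good reduction which splits in $K$, that the mod $p$ representation is surjective, and that $E$ is semi-stable if $p$ is supersingular. His proof passes through Kolyvagin's conjecture. We remove all these assumptions by allowing the conductors to be divisible by $p$.

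\subsubsection{}
Let $K[c]$ be the ring class field of conductor $c$, and put $\cK=\bigcup_cK[c]$. Let $\mathcal P_M$ be the set of primes $\ell\nmid 2Np$ which are inert in $K$ and satisfy $\ell+1\equiv a_\ell(E)\equiv0\pmod{p^M}$. Let $\cN_M$ be the set of their square-free products, and let $\nu(n)$ count the prime factors of $n$. For $n\in\cN_M$ we have Heegner points $y_{np^s}\in E(K[np^s])$ and Kolyvagin's operator $D_n$. They are recalled in \S\ref{sec:points}, where finitely many values of $s$ are excluded.

A \textbf{test vector} is an element $\theta=(\theta_s)$ of $\bigoplus_s\Q_p[\Gal(K[p^s]/K)]$. Modulo $p^M$, the point $D_ny_{np^s}$ is fixed by $\Gal(K[np^s]/K[p^s])$. So if $p^M\theta$ has integral coefficients, we may define the \textbf{derived Heegner point}
$$P_n(\theta)=\sum_s\theta_sD_ny_{np^s}\in E(\cK)\otimes\Q_p/\Z_p\subseteq\rH^1(\cK,E[p^\infty]).$$
It is \textbf{rational over} $\Q$ (resp.\ $K$) if it lies in the image of $E(\Q)\otimes\Q_p/\Z_p$ (resp.\ $E(K)\otimes\Q_p/\Z_p$).

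Given a sequence $\bt=(\theta_k)_{k\geq0}$ of test vectors, put $P_{n,k}=P_n(\theta_k)$. A statement about $P_{n,k}$ holds \textbf{for deep $n$} if, for each $k$ and $\nu$, there is an $M$ such that it holds for all $n\in\cN_M$ with $\nu(n)=\nu$.

\begin{defn}\label{def:adm}
The sequence $\bt$ is \textbf{admissible} if, for deep $n$,
\begin{itemize}
\item[(a)] $pP_{n,k+1}=P_{n,k}$, and
\item[(b)] $P_{n,k}$ is the restriction of a class in $\rH^1(K,E[p^\infty])$ which satisfies the Selmer condition at the primes not dividing $n$.
\end{itemize}
Let $\ord_k(\bt)\leq\infty$ be the least $\nu$ such that every $\cN_M$ contains an $n$ with $\nu(n)=\nu$ and $P_{n,k}\neq0$. Put $\ord(\bt)=\min_k\ord_k(\bt)$. We call $\bt$ \textbf{non-trivial} if $\ord(\bt)<\infty$, and \textbf{primitive} if $\ord_0(\bt)=\infty$ and $\ord_1(\bt)<\infty$.
\end{defn}

The \textbf{classical sequence} $\theta_k=p^{-k}\Tr_{K[1]/K}$ is admissible (\S\ref{sec:KS}). For it, $P_{n,k}$ is Kolyvagin's point $P_n$ modulo $p^k$, and non-triviality is a form of Kolyvagin's conjecture \cite{Kol}. If $E(\cK)[p]=0$, then rationality over $\Q$ means that $P_n\in E(\Q)+p^kE(K[n])$.

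\subsubsection{}
Let $\cD^\pm\simeq(\Q_p/\Z_p)^{r^\pm}$ be the image in $\rH^1(\cK,E[p^\infty])$ of the maximal divisible subgroup of $\Sel(\Q,E^\pm[p^\infty])$. A \textbf{basic family} consists of $r^+$ points
\begin{equation}\label{eq:basic}
P_{n_1,k},\dots,P_{n_{r^+},k}\in\cD^+,\qquad\nu(n_i)=r^+-1,
\end{equation}
which generate a group of $p$-rank $r^+$. When $r^+>r^-$, membership in $\cD^+$ turns out to be automatic for deep $n_i$.

\begin{thm}\label{thm:finite}
Let $E$ be any elliptic curve over $\Q$ and $p$ any prime, and suppose that $r^+>r^-$. Then non-trivial admissible sequences exist, and each of them has a basic family. For any such sequence and any basic family, the following are equivalent.
\begin{enumerate}
\item The group $\sha(E/\Q)[p^\infty]$ is finite.
\item For every $k$ and deep $n$ with $\nu(n)=r^+-1$, the point $P_{n,k}$ is rational over $\Q$.
\item The $r^+$ points \eqref{eq:basic} are rational over $\Q$.
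\end{enumerate}
More precisely, $\cork_{\Z_p}\sha(E/\Q)[p^\infty]$ equals the $p$-rank of the group generated by the points \eqref{eq:basic} modulo the image of $E(\Q)\otimes\Q_p/\Z_p$.
\end{thm}
\begin{proof}
This is proved in \S\ref{sec:prooffinite}.
\end{proof}

The inequality $r^+>r^-$ only concerns the choice of $K$. By \cite[Thm.~B]{FH} we may choose $K$ so that $E^-$ has analytic rank at most one. By Gross--Zagier and Kolyvagin, $\sha(E^-/\Q)$ is then finite and $r^-\leq1$. Since $r^++r^-$ is odd (\S\ref{sec:hyp}), either $r^+>r^-$, or $r^+=0$ and $\sha(E/\Q)[p^\infty]$ is trivially finite.

\subsubsection{}
As no prime is left out, we can treat the whole Tate--Shafarevich group.

\begin{thm}\label{thm:whole}
Let $E$ be any elliptic curve over $\Q$, and choose $K$ so that $E^-$ has analytic rank at most one. For each prime $p$, let $\bt^{(p)}$ be a primitive admissible sequence. Then $\sha(E/\Q)$ is finite if and only if both of the following hold.
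\begin{enumerate}
\item For every $p$ and $k$, the point $P_{n,k}$ is rational over $K$ for deep $n$ with $\nu(n)=\ord(\bt^{(p)})$.
\item For all but finitely many $p$, the point $P_{n,1}$ is rational over $K$ for deep $n$ with $\nu(n)=\ord_1(\bt^{(p)})$.
\end{enumerate}
\end{thm}
\begin{proof}
This is proved in \S\ref{sec:proofwhole}.
\end{proof}

\subsection{Kolyvagin's conjecture with a test vector}
Most of our work goes into the existence assertion.

\begin{thm}\label{thm:exist}
For every triple $(E,p,K)$ there is a primitive admissible sequence $\bt$. If $\bt'$ is any non-trivial admissible sequence, then there are $a\in\Z_p^\times$ and $i\in\Z$ such that $P'_{n,k}=aP_{n,k+i}$ for deep $n$. Here $P_{n,k}$ is read as $0$ if $k<0$.
\end{thm}
\begin{proof}
This is proved in \S\ref{sec:proofexist}.
\end{proof}

Thus the points $P_{n,k}$ are canonical up to a scalar. Whenever the classical sequence is non-trivial, they are Kolyvagin's points.

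\subsection{The construction of Selmer classes \`a la Kolyvagin}
Put $r=\max(r^+,r^-)$, and let $\epsilon$ be the sign for which $r=r^\epsilon$.

\begin{thm}\label{thm:structure}
Let $(E,p,K)$ be arbitrary, and let $\bt$ be a non-trivial admissible sequence.
\begin{enumerate}
\item We have $\ord(\bt)=r-1$.
\item For deep $n$ with $\nu(n)=r-1$, we have $P_{n,k}\in\cD^\epsilon$.
\item Let $\eta$ be a sign and $0\neq w\in\cD^\eta$. For all large $k$ and all $M$, there is an $n\in\cN_M$ such that $P_{n,k}\in\cD^\eta$ and $w$ is a multiple of $P_{n,k}$. One can take $\nu(n)=r-1$ if $\eta=\epsilon$, and $\nu(n)=r$ otherwise.
\end{enumerate}
\end{thm}
\begin{proof}
This is proved in \S\ref{sec:proofstructure}.
\end{proof}

In particular, each non-zero class coming from $E(\Q)\otimes\Q_p/\Z_p$ is a multiple of a single derived Heegner point; compare \cite[Cor.~1.2]{Kim}.

\subsection{The method and its relation to earlier work}
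By a theorem of Cornut and Vatsal \cite{CV}, Heegner points give a non-zero Kolyvagin system $\kappa^\psi$ for all but finitely many finite order characters $\psi$ of the anticyclotomic $\Z_p$-extension. In general these points are not norm compatible. We show that nevertheless every such $\kappa^\psi$, with finitely many exceptions, is a linear combination of the specializations of two fixed $\Lambda$-adic systems. Their denominators are bounded independently of $n$. One of the two can be chosen to have a non-zero specialization $\kappa$ at the trivial character which satisfies the usual condition at $p$. Pontryagin duality then approximates $\kappa$, for all $n$ at once, by finite linear combinations of the $\kappa^\psi$. The coefficients form the test vector.

The use of Heegner points high in the anticyclotomic tower to construct classes over $K$ is due to \c{C}iperiani and Wiles \cite{CW}, and generalized derivatives of Heegner points were introduced by Darmon \cite{Dar}. The exchange of primes in \S\ref{sec:rigid} and the resulting corank formula are Kolyvagin's \cite{Kol}. The other statements there are versions of results in \cite{BD,How,Zan,MZ}, and we prove them because we need them with no hypothesis on $p$. Our Pfaffians play the role of the determinants in Howard's construction \cite[App.~B]{MR}, and the specialization of $\Lambda$-adic systems is modelled on \cite[\S5.3]{MR}. We use the patched cohomology of Sweeting \cite{Swe}, which was also applied to Heegner points by Marannino and Zerman \cite{MZ}.

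Kolyvagin's conjecture itself has been proved under various hypotheses at good primes \cite{Zha,Swe,BCGS,CS,Kim,LZ}, at multiplicative primes \cite{SZ}, and at $p=2$ \cite{Sun}. For $r^+\leq1$, the finiteness of $\sha(E/\Q)$ is obtained at every prime in the preprint \cite{OAI}. We use none of these results.

\begin{rem}
We do not prove that the classical sequence is always non-trivial, nor that the equivalent conditions of Theorem~\ref{thm:finite} hold. Our fields may be ramified at $p$, and the depth $M$ is not made explicit, whereas it is explicit in \cite{Kim}. In the ordinary case of \cite{Kim} the classical sequence is non-trivial by \cite[Thms.~1.4 and 4.4]{Kim}, so Theorem~\ref{thm:finite} concerns the same points. In the supersingular case Kim uses a different auxiliary field.
\end{rem}

\subsection{Standing conventions}\label{sec:hyp}
Put $T=T_pE$, $V=T\otimes\Q_p$ and $W=E[p^\infty]$. Let $\tau$ be a complex conjugation, and let $S$ be the set of places dividing $\infty Np\,\mathrm{disc}(K)$. The root number of $E$ over $K$ is $-1$. Hence $r^++r^-$ is odd, by the $p$-parity theorem \cite[Thm.~1.4]{DD} for $E^\pm$.

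If $E$ has complex multiplication, the primes ramified in its CM field divide $N$, so that field is not $K$. Therefore $V$ is always absolutely irreducible as a $G_K$-module. By \cite{Ser} (see \S4.5 there for the CM case), some $g\in G_K$ acts on $T$ by a scalar of infinite order. The element $h=g\tau g\tau$ is trivial on $\cK$ and acts on $T$ by a scalar $u\neq1$. Put
$$t=\ord_p(u-1).$$
Then $p^t$ kills $E(\cK)[p^\infty]$, and hence the kernel of $\rH^1(L,W)\to\rH^1(\cK,W)$ for every subfield $L$ of $\cK$. The same holds for $E^-$.

We call $p$ \textbf{generic} if it is odd, $E[p]$ is absolutely irreducible over $K$, and $h$ can be chosen with $t=0$. In that case we make such a choice. By \cite{Ser}, all but finitely many $p$ are generic. This notion is needed only for Theorem~\ref{thm:whole}.

\subsection{The plan of this article}
Section~\ref{sec:review} sets up patched cohomology and translates admissible sequences into Kolyvagin systems. Section~\ref{sec:nonvanishing} proves Theorem~\ref{thm:exist}. The applications to Selmer and Tate--Shafarevich groups are in Section~\ref{sec:app}.

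\section{Patched Selmer groups and Heegner points}\label{sec:review}
\subsection{Patched cohomology}
\subsubsection{Coefficients}
Let $\Gamma=\Gal(K_\infty/K)\simeq\Z_p$ be the quotient of $\Gal(K[p^\infty]/K)$ by its torsion subgroup, and put $\Lambda=\Z_p[[\Gamma]]=\Z_p[[X]]$. We consider characters $\psi:\Gamma\to R^\times$ of three kinds: the tautological one with $R=\Lambda$, those of finite order with $R=\Z_p[\psi]$, and the trivial one with $R=\mathbb F_p$ for generic $p$. Put $T_\psi=T\otimes R(\psi)$. We write $\bT$ for this module in the first case, and $V_\psi=T_\psi[1/p]$ in the second.

The induction of $T_\psi$ to $G_\Q$ is $\widetilde T_\psi=T\otimes(R\mathbf e_1\oplus R\mathbf e_2)$. Here $G_K$ acts on $\mathbf e_1,\mathbf e_2$ by $\psi,\psi^{-1}$, and $\tau$ exchanges them. Let $e$ be the Weil pairing, with a basis of $\Z_p(1)$ fixed. Its product with the symmetric form $(\mathbf e_1,\mathbf e_2)=1$, $(\mathbf e_i,\mathbf e_i)=0$ is a perfect alternating pairing $[\ ,\ ]$ on $\widetilde T_\psi$ with values in $R(1)$. By Shapiro's lemma, a class $x$ over $K$ corresponds to a class $\tilde x$ over $\Q$. We obtain a symmetric local Tate pairing $\langle x,y\rangle_v\in R$ at each place $v$ of $\Q$. For the coefficients $V$ and $E[p]$, the induced module splits into the modules attached to $E^+$ and $E^-$, and every class is a sum of two classes with a \textbf{sign}.

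\subsubsection{Ultraprimes}
We follow \cite[\S2]{Swe}. Fix a non-principal ultrafilter on the positive integers. The phrase \emph{almost all $j$} always refers to it. An \textbf{ultraprime} is a sequence of primes $\ell=(\ell_j)$ such that, for each $M$, we have $\ell_j\in\mathcal P_M$ for almost all $j$. Sequences which agree for almost all $j$ are identified. The letters $\sn,\sm$ denote finite sets of ultraprimes, and $n_j=\prod_{\ell\in\sn}\ell_j$. Choosing a counterexample in each $\cN_j$ proves the following \textbf{transfer principle}: a statement holds for deep $n$ if and only if, for each $k$ and $\sn$, it holds for $n_j$ for almost all $j$.

Let $L$ be $\Q$, $K$ or $K[p^s]$. For a finite $p$-primary $G_{L,S}$-module $A$, let $\rH^1_\sn(L,A)$ be the ultraproduct of the groups $\rH^1(G_{L,S\cup n_j},A)$. These have bounded order, so $\rH^1_\sn(L,A)$ is finite. For $T_\psi$ we take the inverse limit over its finite quotients, and for $V_\psi$ we then invert $p$. These operations preserve the long exact sequences of cohomology. The group $\rH^1_\emptyset$ is the usual cohomology of $G_{L,S}$, and localization at $v\in S$ takes values in the usual local cohomology. We omit $L$ when $L=K$.

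\subsubsection{Evaluation}
Put $F=K[p^\infty](W)$. Let $\fG$ be the group of sequences $g=(g_j)$ in $G_\Q$ such that each finite subextension of $F$ is fixed by $g_j$ for almost all $j$. A patched class $x$ defines a homomorphism on $\fG$ by $x(g)=\lim_jx_j(g_j)$, the limit being taken along the ultrafilter in each finite quotient of the coefficients.

Let $x=p^{-k}x'\in\rH^1_\sn(L,V)$, with $x'$ integral. The reduction of $x'$ modulo $p^k$ gives classes $\bar x_j\in\rH^1(L,W)$. Let $[x]=([x]_j)$ be the sequence of their restrictions to $\cK$. It is well defined for almost all $j$.

\begin{lem}\label{lem:eval}
\begin{enumerate}
\item A class $x$ with coefficients in a finite quotient of $T_\psi$ which vanishes on $\fG$ is killed by $p^t$. So evaluation is injective for $V_\psi$, and for $E[p]$ if $p$ is generic.
\item For $x\in\rH^1_\sn(L,V)$ we have
$$x(\fG)\subseteq p^tT\ \Longrightarrow\ [x]=0\ \Longrightarrow\ x(\fG)\subseteq p^{-t}T.$$
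\end{enumerate}
\end{lem}
\begin{proof}
The element $h$ is central in $\Gal(F/\Q)$. In (1) we therefore have $x_j(hg_j)=x_j(g_jh)$ for almost all $j$, for any sequence $(g_j)$ in $G_L$. Hence, for almost all $j$, the identity $(u-1)x_j(g)=(g-1)x_j(h)$ holds for all $g$. This proves (1).

For the first implication in (2), write $p^{-t}x=p^{-k}x'$ and apply (1) to $x'$ modulo $p^k$. If $[x]=0$, then $p^t\bar x_j=0$. This class is then the coboundary of a point whose order is bounded independently of $j$, so it vanishes on $\fG$.
\end{proof}

\subsubsection{Finite and singular parts}
For each $\ell\in\mathcal P_1$ fix a decomposition group in $G_\Q$, a Frobenius element $\mathrm{Fr}_\ell$ in it, and a lift $\sigma_\ell$ of a generator of tame inertia. For an ultraprime $\ell$, the element $\varphi_\ell=\lim_j\mathrm{Fr}_{\ell_j}$ acts on $T$ as an involution of determinant $-1$. The sequences $\mathrm{Fr}_\ell^2=(\mathrm{Fr}^2_{\ell_j})$ and $\sigma_\ell=(\sigma_{\ell_j})$ lie in $\fG$. Put
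$$\alpha_\ell(x)=x(\mathrm{Fr}_\ell^2),\qquad\beta_\ell(x)=(\varphi_\ell\otimes1)\,x(\sigma_\ell).$$
The localization sequence in \'etale cohomology gives an exact sequence
\begin{equation}\label{eq:gysin}
0\to\rH^1_\emptyset(T_\psi)\to\rH^1_\sn(T_\psi)\xrightarrow{\ \beta\ }\bigoplus_{\ell\in\sn}T_\psi\to\rH^2(G_{K,S},T_\psi).
\end{equation}
Since $\ell_j\to-1$ in $\Z_p$, the element $\varphi_\ell$ fixes $\tilde x(\mathrm{Fr}_\ell^2)$ and negates $\tilde x(\sigma_\ell)$. In particular, if $x$ has sign $\eta$, then $\alpha_\ell(x)$ and $\beta_\ell(x)$ lie in the eigenlines of $\varphi_\ell$ with eigenvalues $\eta$ and $-\eta$ respectively.

\begin{lem}\label{lem:rec}
There are units $u_\ell\in R^\times$ such that, for all $x,y\in\rH^1_\sn(T_\psi)$,
$$\sum_{v\in S}\langle x,y\rangle_v+\sum_{\ell\in\sn}u_\ell\bigl(e(\alpha_\ell x,\beta_\ell y)+e(\alpha_\ell y,\beta_\ell x)\bigr)=0.$$
If $R\neq\mathbb F_p$, the terms with $v\neq p$ in the first sum vanish.
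\end{lem}
\begin{proof}
We take the limit of the global reciprocity law. Twice the term at $\ell$ may be computed over $K_{\ell_j}$, where the coefficients are trivial. By the formula for the tame symbol, it is a unit times
$$[\tilde x(\mathrm{Fr}_\ell^2),\tilde y(\sigma_\ell)]+[\tilde y(\mathrm{Fr}_\ell^2),\tilde x(\sigma_\ell)].$$
Write $\varphi_\ell\mathbf e_1=\lambda\mathbf e_2$ with $\lambda\in R^\times$, and put $a=\alpha_\ell x$ and $b=y(\sigma_\ell)$. The first bracket is
$$[a\mathbf e_1+\lambda(\varphi_\ell a)\mathbf e_2,\ b\mathbf e_1-\lambda(\varphi_\ell b)\mathbf e_2]=-2\lambda\,e(\alpha_\ell x,\beta_\ell y).$$
The second is similar, and we may cancel $2$ in $R$. If $R\neq\mathbb F_p$, the local $\rH^1$ at $v\neq p$ is a torsion $R$-module, which gives the last assertion.
\end{proof}

\begin{lem}\label{lem:cheb}
Let $U$ be a finite-dimensional subspace of $\rH^1_\sn(A)$. In each case below there is an ultraprime $q$, outside any given finite set, with the stated property.
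\begin{enumerate}
\item Let $A=V_\psi$ with $\psi^4\neq1$, and let finitely many subspaces of $U$ of dimension at most two be given. Then $\alpha_q$ is injective on each of them.
\item Let $A=V$, or $A=E[p]$ with $p$ generic. Let $U=U^+\oplus U^-$, and let linear forms $\lambda^\pm$ on $U^\pm$ be given. Then $\ker(\alpha_q|_{U^\pm})=\ker\lambda^\pm$.
\end{enumerate}
\end{lem}
\begin{proof}
Evaluation of the classes $\tilde x$ maps $\fG$ to $\Hom(U,\widetilde A)$ in case (1), and to $\bigoplus_\pm\Hom(U^\pm,A^\pm)$ in case (2), where $A^\pm$ is attached to $E^\pm$. The image is a $\Z_p[G_\Q]$-submodule. The module $\widetilde A$ in (1) is absolutely irreducible, and the modules $A^\pm$ in (2) are absolutely irreducible and distinct. So Lemma~\ref{lem:eval}(1) shows that the image spans the target.

Let $g\in\fG$. By Chebotarev's theorem, choose primes $q_j$ with Frobenius conjugate to $g_j\tau$ in larger and larger finite Galois extensions, which contain $K(E[p^j])$ and split the $j$-th cocycles of a basis of $U$. This gives a new ultraprime $q$. Since $\tilde x((g\tau)^2)=(1+\tau)\tilde x(g)$, the map $\alpha_q|_U$ has the same kernel as $x\mapsto(1+\tau)\tilde x(g)$.

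In (1), the space $(1+\tau)\widetilde A$ has dimension two, the required conditions are non-empty and Zariski open, and the image of $\fG$ is Zariski dense. In (2), the spaces $(1+\tau)A^\pm$ are lines, and every element of the target lies in the image after multiplication by a non-zero scalar.
\end{proof}

\subsection{Heegner points}
\subsubsection{The points}\label{sec:points}
Fix a modular parametrization $X_0(N)\to E$ sending $\infty$ to $0$, and an ideal $\mathfrak N$ with $\mathcal O_K/\mathfrak N\simeq\Z/N\Z$. Let $\mathfrak N_0$ be its prime-to-$p$ part, put $\delta=\ord_pN$, and let $\mathcal O_c$ be the order of conductor $c$. We allow $s=0$ and $s>\delta$, but omit $s=0$ if $\mathcal O_K^\times\neq\{\pm1\}$. The points $y_n$ and $y_{np^s}$, for $s>\delta$, are the images of the cyclic $N$-isogenies
$$\mathbb C/\mathcal O_n\to\mathbb C/(\mathfrak N\cap\mathcal O_n)^{-1},\qquad\mathbb C/\mathcal O_{np^s}\to\mathbb C/(\mathfrak N_0\cap\mathcal O_{np^{s-\delta}})^{-1}.$$
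The group $\Gal(K[np^s]/K[p^s])$ is the product over $\ell\mid n$ of cyclic groups $G_\ell=\langle\sigma_\ell\rangle$ of order $\ell+1$. Put $D_\ell=\sum_{i=1}^\ell i\sigma_\ell^i$ and $D_n=\prod_{\ell\mid n}D_\ell$. For $c=np^s$ and $\ell\nmid n$ we have
\begin{equation}\label{eq:ES}
(\sigma_\ell-1)D_\ell=\ell+1-\Tr_{G_\ell},\qquad\Tr_{G_\ell}y_{c\ell}=a_\ell y_c,\qquad\bar y_{c\ell}=\mathrm{Fr}_\ell\,\bar y_c,
\end{equation}
where the bar denotes reduction at any prime above $\ell$; see \cite[\S3]{Gro} and \cite[\S4]{Nek}.

For a character $\psi$ of $\Gamma$ of conductor $p^s$ with $s>\delta$, put $\theta_\psi=\sum_{g\in\Gal(K[p^s]/K)}\psi(g)g$.

\begin{thm}[Cornut--Vatsal]\label{thm:CV}
For all but finitely many $\psi$, the element $\theta_\psi y_{p^s}$ of $E(K[p^s])\otimes\Q(\psi)$ is non-zero.
\end{thm}
\begin{proof}
Fix a character $\chi_0$ of the torsion subgroup of $\Gal(K[p^\infty]/K)$. The result \cite[Thms.~1.10 and 4.1]{CV}, applied to the new quotient $E$, states the following. For $s$ large and any good CM point of conductor $p^s$, some primitive character of $\Gal(K[p^s]/K)$ inducing $\chi_0$ occurs in the image of that point in $E\otimes\mathbb C$. A point is good if $p\nmid N$, or if the endomorphism rings of the two isogenous curves differ at $p$. Our points are good. The choice of a cusp as base point is harmless, by the Manin--Drinfeld theorem. Take $\chi_0=1$. For large $s$ the characters in question are the characters of $\Gamma$ of one fixed order, and these are conjugate over $\Q$.
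\end{proof}

\subsubsection{The derived classes}
We write $\sd$ for symmetric difference.

\begin{prop}\label{prop:heegner}
There are classes $\xi_{\sn,s}\in\rH^1_\sn(K[p^s],V)$ with the following properties. For a test vector $\theta$, put $\xi_\sn(\theta)=\sum_s\theta_s\xi_{\sn,s}$, restricted to a common field $K[p^s]$. Then:
\begin{enumerate}
\item $[\xi_\sn(\theta)]_j=P_{n_j}(\theta)$ for almost all $j$;
\item the localizations of $\xi_\sn(\theta)$ above $p$ lie in $\rH^1_f$;
\item $\alpha_\ell(\xi_{\sn\sd\ell}(\theta))=\beta_\ell(\xi_\sn(\theta))$ for all $\sn$ and $\ell$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $n\in\cN_M$, let $P=D_ny_{np^s}$, and choose $Q$ with $p^MQ=P$. For $\sigma\in G_{K[p^s]}$, choose $R_\sigma\in E(K[np^s])$ with $p^MR_\sigma=(\sigma-1)P$. The point $p^tR_\sigma$ is independent of this choice. So
$$\sigma\mapsto p^tb_n(\sigma),\qquad b_n(\sigma)=(\sigma-1)Q-R_\sigma,$$
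is a cocycle with values in $E[p^M]$, unramified outside $S\cup n$. These classes are compatible as $M$ varies. Let $\xi_{\sn,s}$ be $p^{-t}$ times the patched class which they define. Then (1) is clear.

The image of the cocycle in $\rH^1(K[p^s],E)$ is split by an extension unramified above $p$. Locally above $p$ it is therefore killed by the order of a component group \cite[Prop.~I.3.8]{Mil}, which is independent of $n$ and $M$. This gives (2).

For (3), let $n\ell\in\cN_M$, and put $Y=D_ny_{n\ell p^s}$ and $\Phi=(a_\ell\mathrm{Fr}_\ell-\ell-1)/p^M$. On the reduced curve we have $\mathrm{Fr}_\ell^2-1=p^M\Phi$. The element $\mathrm{Fr}_\ell^2$ is trivial on $\cK$, so we take $R_{\mathrm{Fr}_\ell^2}=0$. By \eqref{eq:ES} we may take $R_{\sigma_\ell}=\frac{\ell+1}{p^M}Y-\frac{a_\ell}{p^M}P$ in $b_{n\ell}$. Reduction above $\ell$ now gives
$$\overline{b_n(\mathrm{Fr}_\ell^2)}=\Phi\bar P,\qquad\overline{b_{n\ell}(\sigma_\ell)}=\frac{a_\ell-(\ell+1)\mathrm{Fr}_\ell}{p^M}\bar P=\mathrm{Fr}_\ell\Phi\bar P,\qquad\overline{b_{n\ell}(\mathrm{Fr}_\ell^2)}=\frac{\ell(\ell+1)}2\Phi\bar Y.$$
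The last point is killed by $2$, because $p^M\Phi\bar Y=0$. Reduction is injective on $W$. In the limit we obtain $\beta_\ell\xi_{\sn\cup\ell,s}=\alpha_\ell\xi_{\sn,s}$ and $\alpha_\ell\xi_{\sn\cup\ell,s}=0=\beta_\ell\xi_{\sn,s}$ for $\ell\notin\sn$. The same computation applies to each Galois conjugate of the points, and (3) follows.
\end{proof}

\subsection{Kolyvagin systems}\label{sec:KS}
Put $K_p=K\otimes\Q_p$. For $\psi$ of finite order, the groups $\rH^0(K_p,V_\psi)$ and $\rH^2(K_p,V_\psi)$ vanish, since $E$ has finite torsion over local fields. So $\rH^1(K_p,V_\psi)$ is a non-degenerate quadratic space of dimension four, in which $\rH^1_f$ is a Lagrangian. We use three settings, each consisting of coefficients $A$ and a local condition.
\begin{itemize}
\item[(I)] $A=V_\psi$ with $\psi^4\neq1$, and the condition $\rH^1_f$ at $p$.
\item[(II)] $A=V$, and a $\tau$-stable Lagrangian of $\rH^1(K_p,V)$.
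\item[(III)] $A=E[p]$ with $p$ generic, and the Kummer images at the places in $S$.
\end{itemize}
Let $\Sel^\sn\subseteq\rH^1_\sn(A)$ be defined by the local condition. Let $\Sel(\sn)$ be the subspace on which $\alpha_\ell=0$ for all $\ell\in\sn$. A \textbf{Kolyvagin system} is a family $\kappa_\sn\in\Sel^\sn$ satisfying
\begin{equation}\label{eq:KS}
\alpha_\ell(\kappa_{\sn\sd\ell})=\beta_\ell(\kappa_\sn)\qquad\text{for all $\sn$ and $\ell$.}
\end{equation}
This forces $\kappa_\sn\in\Sel(\sn)$. Put $\ord(\kappa)=\min\{|\sn|:\kappa_\sn\neq0\}$. In (II) and (III), we call $\kappa$ \textbf{homogeneous} if, for a fixed $\eta$, each $\kappa_\sn$ has sign $\eta(-1)^{|\sn|}$. Every Kolyvagin system is a sum of two homogeneous ones.

By Proposition~\ref{prop:heegner}, the corestrictions of $\xi_{\sn,s}\otimes1$ to $K$ form a Kolyvagin system $\kappa^\psi$ in setting (I), where $p^s$ is the conductor of $\psi$. On $\fG$, the class $\kappa^\psi_\sn$ agrees with $\xi_\sn(\theta_\psi)$.

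We say that $\bt$ \textbf{represents} a Kolyvagin system $\kappa$ for $(V,\rH^1_f)$ if, for each $k$ and $\sn$,
\begin{equation}\label{eq:represent}
P_{n_j,k}=[p^{-k}\kappa_\sn]_j\qquad\text{for almost all }j.
\end{equation}
For instance, the classical sequence represents the system formed by the corestrictions of the $\xi_{\sn,0}$.

\begin{prop}\label{prop:dict}
A sequence $\bt$ is admissible if and only if it represents a Kolyvagin system $\kappa$ for $(V,\rH^1_f)$. In that case $\ord(\bt)=\ord(\kappa)$.
\end{prop}
\begin{proof}
If $\bt$ represents $\kappa$, then it is admissible by the transfer principle, since $\rH^1(K_v,V)=0$ for $v\nmid p$. The equality of orders follows from Lemma~\ref{lem:eval}.

Conversely, let $\bt$ be admissible and fix $\sn$. Choose classes $b_{k,j}$ over $K$ restricting to $P_{n_j,k}$, as in Definition~\ref{def:adm}(b). The classes $b'_{k,j}=p^tb_{k+t,j}$ have the same properties. They also satisfy $pb'_{k+1,j}=b'_{k,j}$, and $b'_{0,j}$ is killed by a power $p^i$ independent of $j$. The lifts of $(b'_{k,j})_j$ to $\rH^1_\sn(E[p^{i+k}])$ form an inverse system of non-empty finite sets. An element of its limit, divided by $p^i$, is a class $\kappa_\sn\in\rH^1_\sn(V)$ satisfying \eqref{eq:represent}.

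For every $k$, the class $p^{-k}\loc_p\kappa_\sn$ lies in the sum of $\rH^1_f(K_p,V)$ and the image of $\rH^1(K_p,T)$. Hence $\loc_p\kappa_\sn\in\rH^1_f$. By Lemma~\ref{lem:eval}(2), we have $\kappa_\sn=\lim_kp^k\xi_\sn(\theta_k)$ as functions on $\fG$. So \eqref{eq:KS} follows from Proposition~\ref{prop:heegner}(3).
\end{proof}

\section{A proof of the non-vanishing theorem}\label{sec:nonvanishing}
\subsection{Rigidity}\label{sec:rigid}
We work in any of the three settings. We have
\begin{equation}\label{eq:dim}
\dim\Sel^\sn\geq2|\sn|\ \text{ in (I)},\qquad\dim(\Sel^\sn)^\pm\geq|\sn|\ \text{ in (II) and (III)}.
\end{equation}
Indeed, in (I) the global Euler characteristic formula and \eqref{eq:gysin} give $\dim\rH^1_\sn\geq2+2|\sn|$, and the local condition has codimension two. In (II) the same argument applies to each sign, with all numbers halved. In (III) the Kummer conditions are self-dual. So by Poitou--Tate duality the Selmer groups of $E^\pm[p]$ over $\Q$ which are relaxed and strict at $n_j$ differ in dimension by $|\sn|$.

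\begin{lem}\label{lem:swap}
Let $\kappa$ be a Kolyvagin system with $\kappa_\sn\neq0$, let $\ell$ be an ultraprime, and let $z$ be a non-zero patched class. In \textup{(II)} and \textup{(III)}, assume that $\kappa$ is homogeneous and that $z$ has a sign. Then there is a $q$, outside any given finite set, such that
$$\alpha_q(z)\neq0\qquad\text{and}\qquad(\alpha_\ell,\beta_\ell)(\kappa_{\sn\sd\{\ell,q\}})\neq(0,0).$$
In \textup{(II)} and \textup{(III)}, if $z$ has the sign of $\kappa_\sn$ and is not proportional to it, we may require $\alpha_q(z)=0$ instead of $\alpha_q(z)\neq0$.
\end{lem}
\begin{proof}
By \eqref{eq:dim} there is a class $y\in\Sel^{\sn\cup\ell}$, linearly independent of $\kappa_\sn$, with $\alpha_{\ell'}y=0$ for $\ell'\in\sn\setminus\ell$. In (II) and (III) we take $y$ of the sign opposite to that of $\kappa_\sn$. By Lemma~\ref{lem:cheb} there is a $q$ satisfying the condition on $z$ and $e(\alpha_qy,\alpha_q\kappa_\sn)\neq0$.

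Apply Lemma~\ref{lem:rec} to $y$ and $\kappa_{\sn\cup q}$. The term at $q$ is non-zero by \eqref{eq:KS}, and the terms away from $q$ and $\ell$ vanish. Hence $(\alpha_\ell,\beta_\ell)(\kappa_{\sn\cup q})\neq(0,0)$. Now apply \eqref{eq:KS} at $\ell$.
\end{proof}

\begin{lem}\label{lem:rigid}
Let $\kappa$ be a Kolyvagin system.
\begin{enumerate}
\item If $\kappa_\sn\neq0$, and $\kappa$ is homogeneous in \textup{(II)} and \textup{(III)}, then $\kappa_\sn$ spans $\Sel(\sn)$.
\item If $\dim\Sel(\sm)=1$ and $\kappa_\sm=0$, then $\kappa=0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Let $x\in\Sel(\sn)$ and $q\notin\sn$. Lemma~\ref{lem:rec} for $x$ and $\kappa_{\sn\cup q}$ gives $e(\alpha_qx,\alpha_q\kappa_\sn)=0$. By Lemma~\ref{lem:cheb}, this proves the claim in (I). In (II) and (III), it shows that $\Sel(\sn)$ has no non-zero class of the sign opposite to that of $\kappa_\sn$. If $x$ has the same sign and is independent of $\kappa_\sn$, choose $q$ with $\alpha_qx=0\neq\alpha_q\kappa_\sn$. Then $\kappa_{\sn\cup q}\neq0$ and $x\in\Sel(\sn\cup q)$ have opposite signs, which we have just excluded.

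(2) In (II) and (III) we may assume that $\kappa$ is homogeneous. Let $z$ span $\Sel(\sm)$. Suppose that $\kappa_\sn\neq0$, with $|\sn\sd\sm|$ as small as possible. For $\ell\in\sn\sd\sm$ we have $\kappa_{\sn\sd\ell}=0$, so $\alpha_\ell\kappa_\sn=\beta_\ell\kappa_\sn=0$. Thus $\kappa_\sn\in\Sel(\sm)$, and $\alpha_\ell z=0$ for all $\ell\in\sn\sd\sm$. This holds for every minimal $\sn$. But for $\ell\in\sn\sd\sm$, Lemma~\ref{lem:swap} gives another minimal set $\sn\sd\{\ell,q\}$ with $q\notin\sm\cup\sn$ and $\alpha_qz\neq0$. This is a contradiction.
\end{proof}

\begin{prop}\label{prop:structure}
Let $\kappa\neq0$ be a Kolyvagin system in \textup{(II)} or \textup{(III)}. Put $d=\ord(\kappa)$ and $\Sigma=\Sel(\emptyset)$.
\begin{enumerate}
\item Every Kolyvagin system is a multiple of $\kappa$.
\item For one sign $\epsilon$ we have $\dim\Sigma^\epsilon=d+1$, and $\kappa_\sn\in\Sigma^\epsilon$ whenever $|\sn|=d$. The integer $d-\dim\Sigma^{-\epsilon}$ is even and non-negative. In particular, $\dim\Sigma$ is odd.
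\item Every line in $\Sigma^\epsilon$ \textup{(}resp.\ $\Sigma^{-\epsilon}$\textup{)} is spanned by a class $\kappa_\sn$ with $|\sn|=d$ \textup{(}resp.\ $d+1$\textup{)}.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:rigid}, every system is a multiple of a non-zero homogeneous component of $\kappa$. This proves (1), and shows that $\kappa$ is homogeneous.

(2) Let $\epsilon$ be the sign of the classes with $|\sn|=d$. They lie in $\Sigma^\epsilon$, since all their singular parts vanish by \eqref{eq:KS}. Fix such an $\sn$ with $\kappa_\sn\neq0$. The kernel of $(\alpha_\ell)_{\ell\in\sn}$ on $\Sigma$ is $\Sel(\sn)=\langle\kappa_\sn\rangle$, so $\dim\Sigma^\epsilon\leq d+1$. For each $\ell\in\sn$, Lemma~\ref{lem:swap} gives a class $\kappa_{\sn\sd\{\ell,q\}}\in\Sigma^\epsilon$ on which $\alpha_\ell\neq0$, while $\alpha_{\ell'}=0$ for the other $\ell'\in\sn$. Hence equality holds.

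Let $U=(\Sel^\sn)^{-\epsilon}$. The map $(\alpha_\ell)_{\ell\in\sn}$ embeds $U$ in a sum of $d$ lines, and it is bijective by \eqref{eq:dim}. By Lemma~\ref{lem:rec}, the form $\sum_\ell u_\ell e(\alpha_\ell x,\beta_\ell y)$ on $U$ is alternating. Its radical is $\ker(\beta|_U)=\Sigma^{-\epsilon}$, which therefore has even codimension.

(3) Let $0\neq z\in\Sigma^{\pm\epsilon}$. There are sets $\sn$ of the required size with $\kappa_\sn\neq0$: to pass from $d$ to $d+1$, add a $q$ with $\alpha_q\kappa_\sn\neq0$. Choose one with the fewest $\ell\in\sn$ such that $\alpha_\ell z\neq0$. If there is such an $\ell$, then $z$ and $\kappa_\sn$ are independent, and Lemma~\ref{lem:swap} replaces $\ell$ by a $q$ with $\alpha_qz=0$. So there is none, and $z\in\Sel(\sn)=\langle\kappa_\sn\rangle$.
\end{proof}

\subsection{Interpolation without norm relations}
Write $y_\psi=\kappa^\psi_\emptyset$ for the class of $\theta_\psi y_{p^s}$.

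\begin{lem}\label{lem:rankone}
For all but finitely many $\psi$, the following hold. The class $y_\psi$ is non-zero and spans $\rH^1_f(K,V_\psi)$. We have $\rH^2(G_{K,S},V_\psi)=0$. The space $\rH^1_\emptyset(V_\psi)$ has dimension two, and $\loc_p$ is injective on it.
\end{lem}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:CV} and Lemma~\ref{lem:rigid}(1). Let $B\subseteq E(K[p^s])\otimes\Q$ be the Galois module generated by $\sum_{\psi'}\theta_{\psi'}y_{p^s}$, where $\psi'$ runs over the conjugates of $\psi$. It is a line over $\Q(\psi)$. As $p$ is totally ramified in this field, $B\otimes\Q_p$ is a simple $\Q_p[\Gamma]$-module. Localization above $p$ is equivariant and does not kill a point of infinite order, so it is injective on $B\otimes\Q_p$.

Thus $\loc_py_\psi\neq0$, and $\loc_p$ is injective on $\rH^1_\emptyset(V_\psi)$. The local groups $\rH^2$ vanish and $\widetilde V_\psi$ is self-dual. Poitou--Tate duality and the Euler characteristic formula give the remaining assertions.
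\end{proof}

Put $\cQ=\mathrm{Frac}(\Lambda)$, $\bH_\sn=\rH^1_\sn(\bT)$, $\bH^2=\rH^2(G_{K,S},\bT)$ and $\bM=\rH^1(K_p,\bT)$. A subscript $\psi$ on these modules denotes localization at the kernel of $\psi:\Lambda\to\Z_p[\psi]$. We write $\spc_\psi$ for specialization and $\mathbf 1$ for the trivial character. The long exact sequences of cohomology give the following for every $\psi$ of finite order.
\begin{itemize}
\item The module $\bM_\psi$ is free of rank four, with reduction $\rH^1(K_p,V_\psi)$. Its pairing is therefore perfect.
\item The module $\bH_{\sn,\psi}$ is free, and its reduction embeds in $\rH^1_\sn(V_\psi)$.
\end{itemize}
For $\psi$ as in Lemma~\ref{lem:rankone}, we have moreover $\bH^2_\psi=0$, and $\loc_p$ maps $\bH_{\emptyset,\psi}$ isomorphically onto a direct summand of $\bM_\psi$ of rank two, with reduction $\rH^1_\emptyset(V_\psi)$. Hence $\bH^2$ is torsion. By Lemma~\ref{lem:rec}, we may identify
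$$G=\bH_\emptyset\otimes\cQ$$
with a Lagrangian of $\bM\otimes\cQ$.

Fix a complementary Lagrangian $C$. A non-zero isotropic vector in a split quadratic space of dimension four lies in exactly two Lagrangians. For $0\neq z\in G$, the one different from $G$ is
$$L(z)=\cQ z\oplus(C\cap z^\perp).$$
For a Lagrangian $L$, let $\spc_\psi L$ be the reduction of $L\cap\bM_\psi$. We can compute $L(z)$ using an isotropic complement to $G\cap\bM_\psi$ in $\bM_\psi$, which exists because $2$ is invertible there. This shows:
\begin{equation}\label{eq:other}
\parbox{0.85\textwidth}{if $z\in G\cap\bM_\psi$ and $\spc_\psi z\neq0$, then $\spc_\psi L(z)$ is the Lagrangian other than $\spc_\psi G$ which contains $\spc_\psi z$.}
\end{equation}

\begin{prop}\label{prop:pf}
There are $\cQ$-linear maps $\ks_\sn:G\to\bH_\sn\otimes\cQ$ with the following properties.
\begin{enumerate}
\item We have $\ks_\emptyset(z)=z$, and the family $\ks(z)=(\ks_\sn(z))_\sn$ satisfies \eqref{eq:KS}.
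\item For $z\neq0$ we have $\loc_p\ks_\sn(z)\in L(z)$.
\item There is a non-zero $f\in\Lambda$ such that $f\ks_\sn(z)$ lies in the image of $(\bH_\sn)_\fP$ for all $z\in\bH_\emptyset$, all $\sn$, and all height one primes $\fP$ of $\Lambda$.
\end{enumerate}
\end{prop}
\begin{proof}
Write $\loc_px=x_G+x_C$. By \eqref{eq:gysin}, the map $x\mapsto(x_G,\beta x)$ is an isomorphism from $\bH_\sn\otimes\cQ$ to $G\oplus\bigoplus_{\ell\in\sn}(T\otimes\cQ)$. Fix a basis $v_1,v_2$ of $T$ with $e(v_1,v_2)=1$. Let $w_{\ell,i}\in\bH_{\{\ell\}}\otimes\cQ$ be the class with zero $G$-component and $\beta_\ell w_{\ell,i}=v_i$. By Lemma~\ref{lem:rec}, the form
$$\omega(x,y)=\langle x_C,y_G\rangle_p+\sum_\ell u_\ell\,e(\alpha_\ell x,\beta_\ell y)$$
is alternating. For $z\in G$ it satisfies
\begin{equation}\label{eq:omega}
\omega(x,z)=\langle x_C,z\rangle_p,\qquad\omega(x,w_{\ell,i})=u_\ell\,e(\alpha_\ell x,v_i).
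\end{equation}

For a list of classes of even length, let $\Pf$ be the Pfaffian of its Gram matrix for $\omega$. For a list $\mathbf x=(x_0,\dots,x_{2\nu})$ of odd length, put
$$\pf(\mathbf x)=\sum_i(-1)^i\Pf(x_0,\dots,\widehat{x_i},\dots,x_{2\nu})\,x_i.$$
This is multilinear and alternating in $\mathbf x$. Expansion along the first row gives $\omega(y,\pf(\mathbf x))=\Pf(y,\mathbf x)$. In particular, $\pf(\mathbf x)$ is orthogonal to each $x_i$. Let $\mathbf x_\sn$ be the list consisting of $z$ followed by the pairs $w_{\ell,1},w_{\ell,2}$ for $\ell\in\sn$, and define
$$\ks_\sn(z)=\prod_{\ell\in\sn}(-u_\ell)^{-1}\cdot\pf(\mathbf x_\sn).$$
The order of the pairs is immaterial. The $G$-component of this class is a multiple of $z$. So \eqref{eq:omega} gives (2), as well as $\alpha_\ell\ks_\sn(z)=0$ for $\ell\in\sn$.

Now let $\ell\notin\sn$ and $a=\alpha_\ell\pf(\mathbf x_\sn)$. Then $\Pf(\mathbf x_\sn,w_{\ell,i})=\omega(\pf(\mathbf x_\sn),w_{\ell,i})=u_\ell e(a,v_i)$. Therefore
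$$\beta_\ell\pf(\mathbf x_\sn,w_{\ell,1},w_{\ell,2})=u_\ell\bigl(-e(a,v_2)v_1+e(a,v_1)v_2\bigr)=-u_\ell a.$$
This proves (1).

For (3), let $G_\Lambda$ be the projection of $\bM$ to $G$, and let $Z$ be its quotient by the image of $\bH_\emptyset$. This is a finitely generated torsion module. Let $f$ generate the product of the characteristic ideals of $\bH^2$ and $Z$. It does not depend on $\sn$. Put $\bH'_\sn=\{x\in\bH_\sn:x_G=0\}$. The quotient $\beta(\bH_\sn)/\beta(\bH'_\sn)\simeq\bH_\sn/(\bH'_\sn+\bH_\emptyset)$ embeds in $Z$. Together with \eqref{eq:gysin}, this shows that the characteristic ideal of the cokernel of $\beta:\bH'_\sn\to\bigoplus_{\ell\in\sn}\bT$ divides $f$.

Choose $x_1,\dots,x_{2|\sn|}\in(\bH'_\sn)_\fP$ whose images form a basis of $\beta(\bH'_\sn)_\fP$. They are obtained from the $w_{\ell,i}$ by a matrix whose determinant $\Delta$ divides $f$ in $\Lambda_\fP$, and
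$$\pf(z,x_1,\dots,x_{2|\sn|})=\Delta\cdot\pf(\mathbf x_\sn).$$
The terms at $p$ in $\omega(z,x_i)$ and $\omega(x_{i'},x_i)$ vanish. So the Gram matrix of the list on the left has entries in $\Lambda_\fP$, and (3) follows.
\end{proof}

Call $\psi$ \textbf{regular} if $\psi^4\neq1$, $\psi(f)\neq0$, and the conclusions of Lemma~\ref{lem:rankone} hold. All but finitely many $\psi$ are regular.

\begin{lem}\label{lem:compare}
Let $\psi$ be regular, and let $z\in\bH_{\emptyset,\psi}$ specialize to $y_\psi$. Then $\spc_\psi L(z)=\rH^1_f(K_p,V_\psi)$ and $\kappa^\psi=\spc_\psi\ks(z)$.
\end{lem}
\begin{proof}
The Lagrangian $\rH^1_f$ contains $\loc_py_\psi$. It is different from $\spc_\psi G$, since $\dim\rH^1_f(K,V_\psi)=1$. So the first claim follows from \eqref{eq:other}. Both sides of the second claim are then Kolyvagin systems in setting (I), and they agree at $\emptyset$. Apply Lemma~\ref{lem:rigid}(2) to their difference.
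\end{proof}

\subsection{The local condition at the trivial character}
\begin{lem}\label{lem:local}
Let $x\in\bM$. If $\spc_\psi x\in\rH^1_f$ for all but finitely many $\psi$, then $\spc_{\mathbf 1}x\in\rH^1_f$.
\end{lem}
\begin{proof}
We work at a prime $v$ of $K$ above $p$. It is infinitely ramified in $K_\infty$. Let $V^0\subseteq V$ be the smallest $G_{K_v}$-stable subspace such that inertia acts on $V/V^0$ through a finite group. It is $V$ if $E$ has potentially supersingular reduction, and a line otherwise. Let $W^0$ be its image in $W$. By Coates and Greenberg \cite[Thm.~2.13 and Prop.~4.3]{CG}, the Kummer image of $E(K_{\infty,w})\otimes\Q_p/\Z_p$ equals the image of $\rH^1(K_{\infty,w},W^0)$ for each $w\mid v$.

Put $T'=\Hom(W^0,\mu_{p^\infty})$, which is a quotient of $T$, and $V'=T'[1/p]$. Let $x'$ be the image of $x$ in $\rH^1(K_v,T'\otimes\Lambda)$. For large $m$, all specializations of $((1+X)^{p^m}-1)x$ lie in $\rH^1_f$. This class therefore lies in the Kummer image at every finite layer, and it is orthogonal to each $E(K_{\infty,w})\otimes\Q_p/\Z_p$. By local duality and the result just quoted, $x'$ is $\Lambda$-torsion.

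It suffices to show that $\spc_{\mathbf 1}x'=0$ in $\rH^1(K_v,V')$. Indeed, $\spc_{\mathbf 1}x$ is then orthogonal to the image of $\rH^1(K_v,V^0)$. This image contains $\rH^1_f(K_v,V)$, as one sees from the formal group over a field of semi-stable reduction, and $\rH^1_f$ is its own orthogonal complement.

If $E$ does not have split multiplicative reduction at $v$, then $\rH^0(K_v,T')=0$. So $\rH^1(K_v,T'\otimes\Lambda)$ has no $X$-torsion, and $x'$ is killed by an element of $\Lambda$ prime to $X$. Hence $\spc_{\mathbf 1}x'=0$.

In the split multiplicative case we have $p\mid N$, so $p$ splits in $K$, $K_v=\Q_p$ and $V'=\Q_p$. Regard $\spc_{\mathbf 1}x'$ as a homomorphism $\chi:\Q_p^\times\to\Q_p$. It kills the Tate period $q_E$, because it lifts to $\rH^1(\Q_p,V)$. It also kills the universal norms from $K_{\infty,w}$. Indeed, these lift to Iwasawa cohomology classes, whose $\Lambda$-valued pairing with the torsion class $x'$ is zero. If $\pi$ generates a positive power of $v$, then $\pi/\bar\pi$ is a universal norm by global class field theory. It is algebraic and has non-zero valuation, while $q_E$ is transcendental by \cite{BDGP}. These two elements therefore span $\Q_p^\times\widehat\otimes\Q_p$, and $\chi=0$.
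\end{proof}

Call $z\in G$ \textbf{integral} if $\ks_\sn(z)$ lies in the image of $(\bH_\sn)_\fP$ for all $\sn$ and all height one primes $\fP$. In that case
\begin{equation}\label{eq:integral}
\ks_\sn(z)(\fG)\subseteq\bigcap_\fP T\otimes\Lambda_\fP=T\otimes\Lambda.
\end{equation}
Every line of $G$ contains a non-zero integral element, by Proposition~\ref{prop:pf}(3). If $z$ is integral and $\spc_{\mathbf 1}\ks(z)=0$, then $z/X$ is integral. This division cannot go on forever, since $\ks_\emptyset(z)=z$. So every line contains an integral $z$ with $\spc_{\mathbf 1}\ks(z)\neq0$. We call such a $z$ \textbf{normalized}.

Given a basis $z_1,z_2$ of $G$, let $\Xi$ be the set of regular $\psi$ for which it is a basis of $\bH_{\emptyset,\psi}$. This set omits only finitely many characters. For $\psi\in\Xi$, write
$$y_\psi=b_1(\psi)\spc_\psi z_1+b_2(\psi)\spc_\psi z_2,$$
and define $\rho_\psi:\Lambda^2\to\Q_p(\psi)$ by $\rho_\psi(F_1,F_2)=b_1(\psi)\psi(F_1)+b_2(\psi)\psi(F_2)$.

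\begin{prop}\label{prop:basis}
There is a basis $z_1,z_2$ of $G$, with $z_1$ normalized and $z_2$ integral, such that:
\begin{enumerate}
\item $\spc_{\mathbf 1}L(z_1)=\rH^1_f(K_p,V)$;
\item if $\rho_\psi(F_1,F_2)=0$ for all $\psi\in\Xi$, then $F_1=0$.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose first that, for some $z\in G$, the class $y_\psi$ is a multiple of $\spc_\psi z$ for all but finitely many $\psi$. Take a normalized $z_1\in\cQ z$, and any integral $z_2$ independent of it. For all but finitely many $\psi$ we have $b_2(\psi)=0\neq b_1(\psi)$. This gives (2), by Weierstrass preparation. For these $\psi$, Lemma~\ref{lem:compare} gives $\spc_\psi L(z_1)=\rH^1_f$. Lemma~\ref{lem:local}, applied to the elements of $\bM$ lying in $L(z_1)$, then gives (1).

Suppose now that there is no such $z$. Then (2) holds for every basis. Indeed, if $(F_1,F_2)\neq0$ were killed by all the $\rho_\psi$, then $z=F_2z_1-F_1z_2$ would be such an element. It remains to arrange (1).

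Write $L_f=\rH^1_f(K_p,V)=L^+\oplus L^-$ according to sign. Let $L^+_0$ be the isotropic line of $\rH^1(\Q_p,V)$ different from $L^+$, and put $L_0=L^+_0\oplus L^-$. The Lagrangians $L_f$ and $L_0$ meet in a line, so they belong to different families. Hence one of them, say $L$, meets $\spc_{\mathbf 1}G$ in exactly a line. Lift a generator of this line to $z\in G\cap\bM_{\mathbf 1}$, and take a normalized $z_1\in\cQ z$. By \eqref{eq:other} we have $\spc_{\mathbf 1}L(z_1)=L$. Thus $\spc_{\mathbf 1}\ks(z_1)$ is a non-zero Kolyvagin system for $(V,L)$. By Proposition~\ref{prop:structure}(2), the Selmer group defined by $L$ has odd dimension.

The Selmer group defined by $L_f$ has the odd dimension $r^++r^-$. By Poitou--Tate duality, the image of $\rH^1(G_{\Q,S},V)$ in $\rH^1(\Q_p,V)$ is an isotropic line, so it is $L^+$ or $L^+_0$. The Selmer groups defined by $L_f$ and $L_0$ therefore differ in dimension by exactly one. We conclude that $L=L_f$.
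\end{proof}

\subsection{The proof of Theorem~\ref{thm:exist}}\label{sec:proofexist}
Take $z_1,z_2$ as in Proposition~\ref{prop:basis}, and put $\kappa=\spc_{\mathbf 1}\ks(z_1)$. This is a non-zero Kolyvagin system for $(V,\rH^1_f)$. We show that it comes from Heegner points.

For $\psi\in\Xi$ and $\mu\in\Q_p(\psi)$, the map $\Tr_{\Q_p(\psi)/\Q_p}(\mu\rho_\psi)$ modulo $\Z_p$ is a character of the compact group $\Lambda^2$. The common kernel of these characters is $\bigcap_\psi\ker\rho_\psi$, on which $F_1=0$. By Pontryagin duality, the subgroup they generate contains every character which depends only on $F_1$. Hence, for each $m\in\Z$, there are elements $\mu_\psi\in\Q_p(\psi)$, all but finitely many of them zero, such that
\begin{equation}\label{eq:dual}
\sum_{\psi\in\Xi}\Tr\bigl(\mu_\psi\rho_\psi(F_1,F_2)\bigr)\equiv p^{-m}\mathbf 1(F_1)\pmod{\Z_p}\qquad\text{for all }(F_1,F_2)\in\Lambda^2.
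\end{equation}
Consider the test vector
$$\theta^{(m)}=\sum_{\psi\in\Xi}\Tr(\mu_\psi\theta_\psi),$$
where the trace is applied to the coefficients. It does not depend on $\sn$. By Lemma~\ref{lem:compare} and linearity, we have
$$\kappa^\psi_\sn=b_1(\psi)\spc_\psi\ks_\sn(z_1)+b_2(\psi)\spc_\psi\ks_\sn(z_2).$$
For $g\in\fG$, the coordinates of $\ks_\sn(z_1)(g)$ and $\ks_\sn(z_2)(g)$ in a basis of $T$ lie in $\Lambda$, by \eqref{eq:integral}. Applying \eqref{eq:dual} to them gives
$$\xi_\sn(\theta^{(m)})(g)\equiv p^{-m}\kappa_\sn(g)\pmod T\qquad\text{for all $\sn$ and all }g\in\fG.$$
Lemma~\ref{lem:eval}(2) now yields $[\xi_\sn(p^t\theta^{(m)})]=[p^{t-m}\kappa_\sn]$. Thus, for each $i\in\Z$, the sequence $\theta_k=p^t\theta^{(k+t-i)}$ represents $p^i\kappa$. It is admissible by Proposition~\ref{prop:dict}.

We have $\kappa\neq0$, and $\kappa_\sn(\fG)\subseteq T$ for all $\sn$. By Lemma~\ref{lem:eval} there is a least $i$ such that $[p^i\kappa_\sn]=0$ for all $\sn$. For this $i$ the sequence is primitive. Finally, by Propositions~\ref{prop:dict} and \ref{prop:structure}(1), every non-trivial admissible sequence represents a non-zero multiple of $\kappa$. The transfer principle gives the uniqueness assertion. \qed

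\section{Detecting the finiteness of Tate--Shafarevich groups}\label{sec:app}
Let $\bt$ be a non-trivial admissible sequence, and let $\kappa\neq0$ be the Kolyvagin system which it represents.

\subsection{Proof of Theorem~\ref{thm:structure}}\label{sec:proofstructure}
The space $\Sigma^\pm=\rH^1_f(K,V)^\pm$ has dimension $r^\pm$. For $x\in\Sigma^\pm$ the sequence $[x]$ is constant, and $x\mapsto[x]$ maps $\Sigma^\pm$ onto $\cD^\pm$. So (1) and (2) follow from Propositions~\ref{prop:dict} and \ref{prop:structure}(2) and the transfer principle.

For (3), write $w=[x]$ with $0\neq x\in\Sigma^\eta$. By Proposition~\ref{prop:structure}(3), we have $x=a\kappa_\sn$ with $a\in\Q_p^\times$ and $\sn$ of the stated size. If $p^ka\in\Z_p$, then \eqref{eq:represent} gives $P_{n_j,k}\in\cD^\eta$ and $w=p^ka\cdot P_{n_j,k}$ for almost all $j$. \qed

\subsection{Proof of Theorem~\ref{thm:finite}}\label{sec:prooffinite}
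Non-trivial admissible sequences exist by Theorem~\ref{thm:exist}. Applying Theorem~\ref{thm:structure}(3) to a basis of $\cD^+[p]$ gives a basic family.

Let $\cR^\pm\subseteq\cD^\pm$ be the image of $E^\pm(\Q)\otimes\Q_p/\Z_p$. It is divisible, and its corank is the rank of $E^\pm(\Q)$, because the kernel of restriction to $\cK$ is killed by $p^t$. Hence
\begin{equation}\label{eq:split}
\cD^\pm\simeq\cR^\pm\oplus(\Q_p/\Z_p)^{s^\pm},\qquad s^\pm=\cork_{\Z_p}\sha(E^\pm/\Q)[p^\infty].
\end{equation}

\subsubsection{$(1)\Leftrightarrow(2)$}
If (1) holds, then $\cD^+=\cR^+$, and (2) follows from Theorem~\ref{thm:structure}(2). If (2) holds, then every element of $\cD^+$ lies in $\cR^+$ by Theorem~\ref{thm:structure}(3), so $s^+=0$.

\subsubsection{$(1)\Leftrightarrow(3)$ and the corank formula}
The group generated by a basic family has $p$-rank $r^+$, so it contains $\cD^+[p]$. By \eqref{eq:split}, its image in $\cD^+/\cR^+$ contains all the $p$-torsion of that quotient. This image therefore has $p$-rank $s^+$. In particular, it is zero exactly when $\sha(E/\Q)[p^\infty]$ is finite. \qed

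\subsection{Proof of Theorem~\ref{thm:whole}}\label{sec:proofwhole}
Recall that $E^-(\Q)$ has rank at most one and that $\sha(E^-/\Q)$ is finite.

\subsubsection{The first condition}
Fix $p$. By Theorem~\ref{thm:structure}, condition (1) at $p$ says that $\cD^\epsilon\subseteq\cR^++\cR^-$. Applying $1+\epsilon\tau$ and using divisibility, we see that this is equivalent to $\cD^\epsilon=\cR^\epsilon$, that is, to $s^\epsilon=0$. If $\epsilon=-$, then $r^+<r^-\leq1$, and so $s^+=s^-=0$. Hence, in either case, condition (1) at $p$ holds if and only if $\sha(E/\Q)[p^\infty]$ is finite.

\subsubsection{The second condition}
Let $p$ be generic and prime to the order of $\sha(E^-/\Q)$. Then $E(\cK)[p]=0$. So $\rH^1_\sn(T)$ is torsion-free, and the maps $\rH^1(K,E[p^k])\to\rH^1(\cK,W)$ are injective. Since $\bt^{(p)}$ is primitive, we have $[\kappa_\sn]=0$, and hence $\kappa_\sn\in\rH^1_\sn(T)$, for every $\sn$.

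At each $v\in S$, the localization of $\kappa_\sn$ maps into $\rH^1_f(K_v,V)$. It therefore lies in the Kummer image of $E(K_v)\widehat\otimes\Z_p$, whose cokernel is torsion-free. So the classes $\kappa_\sn$ modulo $p$ form a Kolyvagin system in setting (III). They restrict to the points $P_{n_j,1}$. This system is thus non-zero, of order $\ord_1(\bt^{(p)})$.

Let $\Sel(\Q,E^\eta[p])$ be the larger of the two groups $\Sel(\Q,E^\pm[p])$. By Proposition~\ref{prop:structure} and the transfer principle, the points $P_{n,1}$ with $n\in\cN_M$ and $\nu(n)=\ord_1(\bt^{(p)})$ generate exactly this group, for every large $M$. Hence condition (2) at $p$ is equivalent to $\sha(E^\eta/\Q)[p]=0$. If $\eta=-$, then $\sha(E^-/\Q)[p]=0$ and the larger group has dimension one, so $\Sel(\Q,E[p])=0$. In either case, condition (2) at $p$ holds if and only if $\sha(E/\Q)[p]=0$.

The torsion group $\sha(E/\Q)$ is finite exactly when all its primary parts are finite and all but finitely many of them vanish. This proves the theorem. \qed

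\end{document}
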